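# Existence and partial regularity of minimizers for finitely-strained incompressible solids with an energy-controlled stress

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hyperelastic equilibria are studied under the exact constraint $\det\nabla y=1$ in any dimension $d\ge2$. The stored energy has an energy-controlled stress and grows like $|F|^p+|\mathrm{Cof}\,F|^p$ with $p>d$. If it is quasiconvex, minimizers exist. If it is strongly quasiconvex, every minimizer is $C^{1,\beta}$ on an open set of full measure. Neither Lipschitz continuity nor nondegeneracy of the minimizer is assumed. Both results rest on a volume-preserving cut-off built from compositions of deformations. The examples include three-dimensional Ogden materials.

## 1 Introduction

Rubber-like solids are usually modelled by deformations with $\det\nabla y=1$. For polyconvex energies, minimizers have been known to exist since Ball's work [2], but their smoothness, even on a nonempty open set, has remained open; cf. [4]. Without the constraint, Evans [15] proved smoothness outside a closed null set. His proof compares $y$ with a convex combination of $y$ and an affine map, and such a combination does not preserve volume. The same obstacle has blocked an existence theory for quasiconvex incompressible energies. Conti and Dolzmann [9] point out this lack of a determinant-preserving cut-off explicitly.

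The closest regularity result is due to Evans and Gariepy [16]. It concerns planar minimizers that are assumed to be Lipschitz and to satisfy a nondegeneracy condition. Euler–Lagrange equations were derived under additional integrability in [8]. Cut-offs that preserve injectivity, though not volume, are known for planar bi-Lipschitz [7] and quasiconformal [6] maps; see also [1] for planar lower semicontinuity. The constructions with prescribed Jacobian in [20] need $p<d$. The recent approximation of three-dimensional Sobolev homeomorphisms by diffeomorphisms [22] does not assert preservation of volume.

Our starting point is the use of the *energy-controlled stress* in Roubíček's Eulerian thermo-viscoelastodynamics [23], a condition going back to Ball [4]. There the energy bound makes the Cauchy stress integrable, so that it can be paired with the Lipschitz velocity supplied by a multipolar viscosity. We apply this principle in statics, with no regularizing term. The main features are:

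- every competitor is obtained by *composition*, so that its energy is estimated multiplicatively;
- a deformation close to the identity is joined to the identity *without changing volume*, at a cost linear in its excess;
- the stress control gives the equilibrium equation in the actual configuration, and makes large strains negligible when this equation is linearized.

To our knowledge, this yields the first partial regularity theorem for incompressible elasticity without a-priori assumptions on the minimizer, and the first existence theorem for general quasiconvex incompressible energies in three dimensions. The restrictions on growth are discussed in Remark 4.4.

Several tools are borrowed. Averaging a composition over translations comes from [9]. Pull-backs by immersions, reversal of a transition by a threefold composition, and shrinking towards a boundary follow the deformation theory of homeomorphisms [14, 24, 25]. Step 2 below is inspired by Nash's corrugations [21]. The volume correction combines [11] and [12], and the blow-up arguments follow [15, 17].

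Section 2 formulates the problem. Section 3 states and proves the theorem, and Section 4 gives examples.

## 2 The incompressible problem and its energetics

Let $\Omega\subset\mathbb R^d$ be a bounded Lipschitz domain and let $W:\mathrm{SL}(d)\to[0,\infty)$ be the stored energy. We consider
$$\mathcal I(y)=\int_\Omega W(\nabla y)\,dX .$$
The deviatoric Cauchy stress $T(F)$ is the traceless matrix determined by
$$T(F){:}B=\tfrac{d}{ds}W(e^{sB}F)\big|_{s=0}\qquad\text{for all traceless }B .$$
If the body is transported by a solenoidal velocity $v$, then $\dot F=(\nabla v)F$ and $\frac{d}{ds}W(F)=T(F){:}\nabla v$. Under the control $|T|\le C(1+W)$, a Lipschitz flow therefore changes $1+W$ by a bounded factor, however rough the deformation is.

We shall also compose rough maps with each other. For $\det F>0$, define the *excess density*
$$\omega(F)=s^2+s^p,\qquad s=|F-I|+|F^{-1}-I| .$$
Since $FG-I=(F-I)+(G-I)+(F-I)(G-I)$, we have
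$$\begin{gathered}\omega(FG)\le C\big(\omega(F)+\omega(G)+\omega(F)\omega(G)\big),\\ \omega(F^{-1})=\omega(F),\qquad \omega(A^{-1}FA)\le(|A||A^{-1}|)^p\,\omega(F).\end{gathered}\tag{2.1}$$
On $\mathrm{SL}(d)$ we have $F^{-1}=\mathrm{Cof}\,F^\top$, so $1+\omega(F)$ is comparable to $|F|^p+|\mathrm{Cof}\,F|^p$. For $d=2$ this is the standard growth $|F|^p$.

## 3 Analytical results: existence and partial regularity

Three kinds of competitors are needed. The first equals $y$ inside a domain and is affine outside; it serves to exploit quasiconvexity. The second is affine inside and equals $y$ outside; it serves to exploit minimality. The third is the composition of $y$ with a smooth flow. Most of the proof is devoted to the first two.

We write $B_R=B(0,R)$, $J_f=\det\nabla f$ and $\alpha=1-d/p$. The mean value over $U$ is denoted by $(\cdot)_U$.

**Definition 3.1.** Let $\mathcal A(U)$ be the set of continuous injective $y\in W^{1,p}(U;\mathbb R^d)$ with $J_y=1$ a.e. and $\omega(\nabla y)\in L^1(U)$. A map $y\in\mathcal A(\Omega)$ is a *local minimizer* if $\mathcal I(y)\le\mathcal I(\tilde y)$ for all $\tilde y\in\mathcal A(\Omega)$ that equal $y$ outside a compact subset of $\Omega$.

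The energy $W$ is *quasiconvex* if, for every $M$, there is $c_M\ge0$ such that
$$\int_{\mathbb R^d}\big(W(A\nabla z)-W(A)\big)\,dX\ \ge\ c_M\int_{\mathbb R^d}\omega(\nabla z)\,dX\tag{3.1}$$
whenever $A\in\mathrm{SL}(d)$, $|A|\le M$, $z\in\mathcal A(B_R)$ for all $R$, and $z-\mathrm{id}$ has compact support. It is *strongly quasiconvex* if every $c_M$ can be taken positive.

This is $W^{1,p}$-quasiconvexity [5], tested only on volume-preserving homeomorphisms. We assume
$$\begin{gathered}d\ge2,\qquad p>d,\qquad 0\le W\in C^2(\mathrm{SL}(d)),\\ \omega/C-C\le W\le C(1+\omega),\qquad |T|\le C(1+W).\end{gathered}\tag{3.2}$$

**Theorem 3.2 (Existence and partial regularity of minimizers).** *Let (3.2) hold.*

*(i) If $W$ is quasiconvex, then $\mathcal I$, extended by $+\infty$ outside $\mathcal A(\Omega)$, is sequentially weakly lower semicontinuous on $W^{1,p}$. For every $y_0\in\mathcal A(\Omega)$ and every $\Gamma\subset\partial\Omega$ of positive surface measure, it attains its minimum under the condition $y=y_0$ on $\Gamma$.*

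*(ii) If $W$ is strongly quasiconvex and $y$ is a local minimizer, then*
$$\Omega_0=\Big\{X\in\Omega:\ \liminf_{R\to0}\big(\omega(A^{-1}\nabla y)\big)_{B(X,R)}=0\ \text{ for some }A\in\mathrm{SL}(d)\Big\}$$
*is open, $|\Omega\setminus\Omega_0|=0$, and $y\in C^{1,\beta}_{\rm loc}(\Omega_0)$ for every $\beta<1$.*

*Proof.* There are ten steps. Steps 1–7 construct the cut-off, and Steps 8–10 apply it.

***Step 1: Conventions and pull-backs.*** Call $f$ *regular* if it is a local homeomorphism in $W^{1,p}_{\rm loc}$, $J_f$ equals a positive continuous function a.e., and $\omega(\nabla f)\in L^1_{\rm loc}$. Local inverses of regular maps are regular, with gradient $(\nabla f)^{-1}\circ f^{-1}$; see [18, Ch. 5]. If $f$ and $g$ are regular, composition with $g$ is locally bounded on $L^p$. Mollifying $f$ then shows that $f\circ g\in W^{1,p/2}_{\rm loc}$ and that the chain rule holds. Hence $f\circ g$ is regular as soon as its excess density is locally integrable.

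Steps 2–6 take place on slabs $S(a,b)=\mathbb R^{d-1}\times(a,b)$, with points $X=(X',t)$. A map $f$ is *$n$-periodic*, $n\in\mathbb N$, if $f-\mathrm{id}$ is $n\mathbb Z^{d-1}$-periodic. The integral of a periodic function over its slab, per unit horizontal area, is denoted by $\langle\cdot\rangle$. Conjugation by the rotation $(X_1,t)\mapsto(-X_1,-t)$ turns every statement upside down. Put
$$\|f\|_*=\|f-\mathrm{id}\|_\infty+\|\log J_f\|_\infty .$$

Call $f$ *tame* if it is periodic, regular and injective, $\|f\|_*\le1/100$, and two quantities obey given bounds: the integrals of $\omega(\nabla f)$ over unit balls, and a Hölder seminorm of $\log J_f$. On a slightly smaller slab, $f^{-1}$ is then tame, and both $f$ and $f^{-1}$ are $\alpha$-Hölder on unit balls by Morrey's inequality.

In Steps 3–5, constants and Hölder exponents depend only on $d$, $p$ and these bounds, and *not on the period*. The words "uniformly Hölder" refer to such constants. The exponent $\beta>0$ may decrease from line to line.

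A smooth orientation-preserving local diffeomorphism $\Psi$ has *bounded geometry* if $\nabla\Psi$, $(\nabla\Psi)^{-1}$ and $\nabla^2\Psi$ are bounded. It is then injective on balls of a fixed radius. If $f$ is tame near the range of $\Psi$ and $\|f\|_*$ is small, define
$$\Psi^*f(X)=\Psi^{-1}\big(f(\Psi(X))\big),$$
using the branch of $\Psi^{-1}$ near $X$. This map is injective, because two points with the same image are close together and have the same image under $\Psi$. If it is periodic, it is tame by (2.1), and $\|\Psi^*f\|_*\le C\|f\|_*$.

***Step 2: A bounded immersion of a half-space.*** We claim that for each $\delta>0$ there is a smooth, 1-periodic, orientation-preserving local diffeomorphism $\varphi:\{t>0\}\to\mathbb R^d$ with the following properties. It is the identity for $t\ge1$, it maps $\{0<t\le1\}$ into $\{|t|\le1\}$, the difference $\varphi-\mathrm{id}$ is bounded, and for $t\le5$
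$$|\nabla\varphi|\le Ct^{-1-\delta},\qquad|(\nabla\varphi)^{-1}|\le Ct^{1-\delta},\qquad|\nabla^2\varphi|\le Ct^{-2-\delta}.\tag{3.3}$$

*A planar model.* Take a smooth unit-speed curve $\gamma:[0,\infty)\to\mathbb R^2$ with $\gamma(s)=(0,-s)$ for $s\le1$, which eventually runs round a circle forever. Let $\nu$ be its unit normal, with $\nu(0)=(1,0)$. Consider the comb
$$K=\{t>-1\}\cup\bigcup_{j\in\mathbb Z}(j-b,j+b)\times\mathbb R .$$
Let $\pi$ be the identity on $\{t>-1\}$, and put $\pi(j+x,t)=(j,0)+\gamma(-t)+x\nu(-t)$ for $|x|<b$, $t\le0$. For small $b$, the map $\pi$ has bounded geometry and sends $K\cap\{t\le1\}$ into a horizontal strip of bounded height.

For a large integer $\Lambda$, take a smooth embedded 1-periodic curve of length $\Lambda$ per period, which follows $\{t=0\}$ except for one hairpin inside each tooth of $K$. Only the lengths of the straight sides of the hairpins are to depend on $\Lambda$. Its normal coordinates $N(u,t)$, with arclength $u$, have bounded geometry and values in $K$ for $|t|\le b'$, uniformly in $\Lambda$.

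By isotopy extension on the cylinder, $(x,t)\mapsto N(\Lambda x,t)$ extends to a 1-periodic embedding of $\{t\ge-b'\}$ that is the identity for $t\ge1$. Its image consists of the collar and the region above the curve, so it lies in $K$. Compose it with $\pi$ and conjugate by a dilation with a large integer factor.

In this way, for every $a\in(0,1]$ we obtain $a'\in(0,a)$ and, for all large $\Lambda$, a 1-periodic local diffeomorphism $G$ of $\{t\ge-a'\}$ such that:

- $G$ is the identity for $t\ge a$ and maps $\{-a'\le t\le a\}$ into $\{|t|\le a\}$;
- $(u,t)\mapsto G(u/\Lambda,t)$ has bounded geometry on $\{|t|\le a'\}$, uniformly in $\Lambda$.

*The model in $\mathbb R^d$.* Let $G_i$ be such a map acting on the variables $(X_i,t)$, with parameters $a_1=1$ and $a_{i+1}=a_i'$. Let $\chi$ be smooth with $\chi'>0$, $\chi(t)=a_{d-1}'\Lambda t$ for $|t|\le1/\Lambda$, and $\chi(t)=t$ for $t\ge1$. Put
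$$g(X)=G_1\circ\dots\circ G_{d-1}(X',\chi(t)).$$
This map is the identity for $t\ge1$ and sends $\{-1/\Lambda\le t\le1\}$ into $\{|t|\le1\}$. Rescaling $X_i$ commutes with $G_j$ for $j\ne i$. Therefore, on $\{|t|\le1/\Lambda\}$,
$$|\nabla g|\le C_0\Lambda,\qquad|(\nabla g)^{-1}|\le C_0/\Lambda,\qquad|\nabla^2g|\le C_0\Lambda^2,\tag{3.4}$$
with $C_0\ge1$ *independent of $\Lambda$*.

*Iteration.* Let $g_k=\Lambda^{-k}g(\Lambda^k\cdot)$ and $\varphi=g_0\circ g_1\circ g_2\circ\cdots$. If $\Lambda^{-k-1}\le t\le\Lambda^{-k}$, the factors after $g_k$ act trivially. Each $g_j$ with $j<k$ is then evaluated in $\{|t|\le\Lambda^{-j-1}\}$, where (3.4) applies. The three quantities in (3.3) are thus bounded respectively by
$$C_\Lambda(C_0\Lambda)^k,\qquad C_\Lambda(C_0/\Lambda)^k,\qquad C_\Lambda(k+1)(C_0\Lambda)^{2k}.$$
Choosing $\Lambda^\delta>C_0^2$ proves the claim.

*Consequences.* For small $c$ and $Y,Y'\in B_X:=B(X,ct^{1+2\delta})\subset B(X,t/2)$, (3.3) gives
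$$\begin{gathered}|\nabla\varphi(X)^{-1}\nabla\varphi(Y)-I|\le Ct^{-1-2\delta}|X-Y|\le\tfrac12,\\ |Y-Y'|\le Ct^{1-\delta}|\varphi(Y)-\varphi(Y')|,\qquad\varphi(B_X)\supset B(\varphi(X),t^{3\delta}/C).\end{gathered}\tag{3.5}$$
Cover $B(X,t/2)$ by $Ct^{-2d\delta}$ such balls and change variables on each. For $u\ge0$ and $t\le1$, this gives
$$(u\circ\varphi)_{B(X,t/2)}\le Ct^{-3d\delta}\int_{B(X,C)\cap S(-2,2)}u .\tag{3.6}$$
For periodic $u$, summation over dyadic layers yields
$$\langle t^{-1/2}\,u\circ\varphi\rangle\le C\langle u\rangle\qquad\text{if }3d\delta<\tfrac12 .\tag{3.7}$$

***Step 3: Cutting off a conjugated translation.*** Let $f$ be tame on $S(-6,6)$. For small $\xi\in\mathbb R^d$ we construct periodic injective maps $q_\xi$ on $\{t<3\}$, jointly continuous in $(\xi,X)$, such that
$$q_\xi=\mathrm{id}\ \text{ for }t\le0,\qquad q_\xi=f^{-1}(f+\xi)\ \text{ for }t\ge2 .$$
Moreover, $q_\xi$ and $\log J_{q_\xi}$ are uniformly Hölder, and for small $r$
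$$\|q_\xi\|_*\le C|\xi|^\beta,\qquad\int_{B_r}\langle\omega(\nabla q_\xi)\rangle\,d\xi\le C .\tag{3.8}$$

Put $\gamma=3\delta/\alpha$, and fix $\delta$ so small that $2p\delta+3d\gamma<1/2$. Let $h=f\circ\varphi$. By (3.5) and the Hölder continuity of $f^{-1}$, for $|v|\le ct^\gamma$ there is a unique point $X\oplus v\in B_X$ with $h(X\oplus v)=h(X)+v$. It satisfies
$$|X\oplus v-X|\le Ct^{1-\delta}|v|^\alpha .\tag{3.9}$$
After decreasing $c$, uniqueness gives $(X\oplus v)\oplus v'=X\oplus(v+v')$ for such $v,v'$. We use $x=h(X)$ as a local coordinate.

For $j\ge0$, let $\eta_j$ be a standard mollifier of radius $c2^{-(j+2)\gamma}$. Put
$$\chi_j(X)=\int\mathbf 1_{\{t>2^{-j}\}}(X\oplus v)\,\eta_j(v)\,dv\qquad\text{for }t>2^{-j-2},$$
and $\chi_j=0$ otherwise. Then $\chi_j=1$ for $t\ge2^{1-j}$ and $\chi_j=0$ for $t\le2^{-j-1}$. In the coordinate $x$, the function $\chi_j$ is a convolution, so its derivatives of order $i$ are $O(2^{ij\gamma})$. Hence $\rho=(1-8^{-\gamma})\sum_j8^{-j\gamma}\chi_j$ equals $1$ for $t\ge2$, and
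$$t^{3\gamma}/C\le\rho\le Ct^{3\gamma},\qquad|\nabla_x\rho|\le Ct^{2\gamma},\qquad|\nabla_x^2\rho|\le C .$$

For $t>0$ define $q_\xi(X)=X\oplus\rho(X)\xi$. Locally,
$$q_\xi=\varphi^{-1}\circ f^{-1}\circ\vartheta\circ f\circ\varphi,\qquad\vartheta(x)=x+\rho\,\xi,\tag{3.10}$$
and $|\nabla\vartheta-I|\le1/2$ for small $\xi$. Two points with the same image $Y$ both lie in the coordinate ball around $Y$, where $\vartheta$ is injective. Since $q_\xi$ maps $\{t>0\}$ into itself, its extension by the identity is injective. By (3.9) the extension is continuous.

Abbreviating $q=q_\xi(X)$, we have
$$\log J_{q_\xi}(X)=\log\frac{J_\varphi(X)}{J_\varphi(q)}+\log\frac{J_f(\varphi(X))}{J_f(\varphi(q))}+\log(1+\xi{\cdot}\nabla_x\rho).$$
By (3.5) and (3.9), the first term is $O(t^{6\delta}|\xi|^\alpha)$. The second is bounded by a constant times a positive power of $t^{3\gamma}|\xi|$, and the third is $O(t^{2\gamma}|\xi|)$. Thus $q_\xi-\mathrm{id}$ and $\log J_{q_\xi}$ are $O(t^\beta|\xi|^\beta)$.

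By (3.10), both functions are also $\beta$-Hölder on $B(X,ct^N)$ with constant $Ct^{-N}$, for some $N$. Use this bound when $|X-Y|\le ct^{2N/\beta}$, and the decay in $t$ otherwise. This shows that both are uniformly Hölder.

Finally, (2.1), (3.3), (3.5) and (3.10) give
$$\omega(\nabla q_\xi)\le Ct^{-2p\delta}\big(1+\omega(\nabla f^{-1})(h+\rho\xi)\big)\big(1+\omega(\nabla f)\circ\varphi\big).$$
For fixed $X$, the integral of the first bracket over $\xi\in B_r$ is at most $C\rho^{-d}\le Ct^{-3d\gamma}$. Now (3.7) yields (3.8). In particular, for a.e. $\xi$ the map $q_\xi$ is regular, also across $\{t=0\}$.

***Step 4: Reversing a transition.*** Let $f_0,f_1,f_2$ be tame on $S(-12,12)$, with a common period and $\|f_i\|_*\le\varepsilon$. Suppose that $f_2=f_1$ for $t\le-1$ and $f_2=f_0$ for $t\ge1$. We claim that for each small $r$ there is a regular $g$ on $S(-11,11)$, with the same period, such that
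$$\begin{gathered}g=f_0\ \text{ for }t\le-9,\qquad g=f_1\ \text{ for }t\ge9,\\ \langle\omega(\nabla g)\rangle\le C_r,\qquad\|g\|_*\le C(\varepsilon+r^\beta).\end{gathered}\tag{3.11}$$
Moreover, $\log J_g$ is uniformly Hölder, independently of $r$.

For $\xi,\zeta\in B_r$, put $u_\xi=f_2^{-1}(f_1+\xi)$ for $t\ge-3$, and $v_\zeta=f_0(f_2^{-1}+\zeta)$ for $t\le3$. On $S(-3,-2)$ we have $u_\xi=f_1^{-1}(f_1+\xi)$. Step 3 therefore continues $u_\xi$ so that it is the identity for $t\le-5$. Likewise Step 3, applied upside down to $f_0^{-1}$, continues $v_\zeta$ so that it is the identity for $t\ge5$. By (3.8), (2.1) and Fubini's theorem, the integrals of $\langle\omega(\nabla u_\xi)\rangle$ and $\langle\omega(\nabla v_\zeta)\rangle$ over $B_r$ are bounded.

Let $m_\xi(X)=X+\chi(t)\xi$, where $\chi$ is smooth, equals $1$ for $|t|\le7$, and vanishes for $|t|\ge8$. Define
$$g=f_0\circ m_\zeta\circ u_\xi\quad\text{for }t<1,\qquad g=v_\zeta\circ m_\xi\circ f_1\quad\text{for }t>-1 .$$
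For $|t|<1$ both formulas give $f_0\big(f_2^{-1}(f_1+\xi)+\zeta\big)$.

For $|t|\ge6$ only one rough factor is present, and the energy bound is immediate. On $S(-6,1)$ we have $g=f_0(u_\xi+\zeta)$, so
$$\int_{B_r}\omega(\nabla g(X))\,d\zeta\le C\big(1+\omega(\nabla u_\xi(X))\big).$$
On $S(-1,6)$ we have $g=v_\zeta(f_1+\xi)$, so
$$\int_{B_r}\omega(\nabla g(X))\,d\xi\le C\big(1+\omega(\nabla f_1(X))\big)\int_{B(X,1)}\big(1+\omega(\nabla v_\zeta)\big).$$
Integrate in $X$, using the tameness of $f_1$, and then in the remaining parameter. Some pair $(\xi,\zeta)$ gives a regular $g$ with the energy bound in (3.11). The other assertions follow from Step 3 and the product rule for Jacobians.

***Step 5: A crude transition to the identity.*** We claim that there are $0<t_\infty<L$, depending only on $d$, with the following property. Let $f$ be tame on $S(-L,L)$, and let $\varepsilon=\|f\|_*$ and $r$ be small. Then there is a continuous $g$ with the same period such that:

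- $g=f$ for $t\le0$, $g=\mathrm{id}$ for $t\ge t_\infty$, and $g$ is regular for $t<t_\infty$;
- the two bounds in (3.11) hold;
- $\log J_g$ is uniformly Hölder on each ball $B(X,(t_\infty-t)/2)$, $0\le t<t_\infty$, after rescaling the ball to unit size.

We use Hirsch's theorem [19]: in positive codimension, taking the differential is a bijection from regular homotopy classes of immersions onto homotopy classes of tangent-bundle monomorphisms.

Let $\mathbb T=\mathbb R^{d-1}/\mathbb Z^{d-1}$ and $\iota X'=(X',0)$. There is an immersion $\Theta_0:\mathbb T\to\mathbb R^d$ whose differential is homotopic to the constant $\iota$. The same is true of $\Theta_1=\Theta_0(2\,\cdot)$, so the two are joined by a smooth regular homotopy $\Theta_s$. Let $\nu_s$ be its positive unit normal. Fix a large integer $m$ and put, for $k\ge0$,
$$\Theta_s^k=2^{-k}m^{-1}\iota+\Theta_s,\qquad N_s^k=(1+s)\nu_s .$$
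The $\Theta_s^k$ are immersions positively transversal to $N_s^k$, uniformly in $k$ and $s$.

For $k=0$ we change the family, keeping its end at $s=1$. The maps $m^{-1}\iota$ and $\Theta_1^0$ are immersions $\mathbb R^{d-1}/m\mathbb Z^{d-1}\to\mathbb T\times\mathbb R$ with homotopic differentials. Let $\Theta_s^0$ be the lift of a regular homotopy between them, corrected by translations so that it has these endpoints. Let $N_s^0$ be a positively transversal field joining $e_d$ to $2\nu_1$. Such a field exists because positive transversality is a convex condition.

For small $b>0$, the maps
$$\Phi_s^k(X)=\Theta_s^k(X')+bt\,N_s^k(X'),\qquad|t|\le25,$$
have uniformly bounded geometry and take values in a fixed slab. The map $\Phi_0^0$ is linear, and
$$\Phi_1^k(X)=\Phi_0^{k+1}(2X).\tag{3.12}$$
If $f$ is $n$-periodic, its pull-backs by $\Phi^k_s$ are $2^kmn$-periodic.

Fix a large integer $N$. For $0\le j<N$, let $f_0,f_1,f_2$ be the pull-backs of $f$ by
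$$\Phi^k_{j/N}(X',t+10),\qquad\Phi^k_{(j+1)/N}(X',t-10),\qquad\Phi^k_{s(t)}(X',\psi(t)),$$
respectively. Here $(s,\psi)$ is smooth, equals $((j+1)/N,\,t-10)$ for $t\le-1/2$ and $(j/N,\,t+10)$ for $t\ge1/2$, and satisfies $\psi'\ge1$, $|s'|\le C/N$. For $N$ large, independently of $k$, the third map has bounded geometry.

Step 4 now gives a block that equals a vertical translate of $(\Phi^k_{j/N})^*f$ near $t=-10$, and one of $(\Phi^k_{(j+1)/N})^*f$ near $t=10$. Stack these $N$ blocks. With $H=20N$, we obtain a regular map $g_k$ on $S(-1,H+1)$ that obeys the bounds of Step 4 uniformly in $k$.

Place $2^{-k}g_k(2^k\cdot)$ on the layer $t_k\le t\le t_{k+1}$, where $t_k=2H(1-2^{-k})$. By (3.12), consecutive pieces agree near their common boundary. The $k$-th layer contributes at most $C_r2^{-k}$ to $\langle\omega(\nabla g)\rangle$, and the displacement in it is at most $2^{-k}$. The map therefore extends by the identity to $t\ge2H$, continuously and in $W^{1,p}_{\rm loc}$. Undoing the linear conjugation by $\Phi_0^0$ proves the claim, with $t_\infty=2bH$ and $L$ large.

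***Step 6: Making the cost linear in the excess.*** The cost $C_r$ does not become small with the excess of $f$. We use $\varphi$ once more to confine this cost to a very thin layer.

Fix $\kappa\in(0,\frac12]$ and $E$. Let $\tau\in(0,1]$, and let $f$ be periodic, regular, injective and volume-preserving on $S(-4,4)$. Assume, with $\varepsilon$ small, that
$$\int_B\omega(\nabla f)\le E\tau^\kappa\ \text{ for unit balls }B,\qquad\|f-\mathrm{id}\|_\infty\le\varepsilon\tau^\kappa .$$
Take $\varphi$ from Step 2 with $3(p+d)\delta=\kappa$. By (3.5), the pull-back $z=\varphi^{-1}\circ f\circ\varphi$ is defined and injective on $S(\tau/8,3)$, and $z=f$ for $t\ge2$. From (3.5) and (2.1) we get
$$\begin{gathered}t^{-1}|z-\mathrm{id}|+|\log J_z|\le Ct^{-3\delta}\,|f-\mathrm{id}|\circ\varphi,\\ \omega(\nabla z)\le Ct^{-3p\delta}\big(\omega(\nabla f)+|f-\mathrm{id}|^2\big)\circ\varphi,\end{gathered}\tag{3.13}$$
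with $C$ independent of $E$.

Consider a ball of radius comparable to $t$ at height $t\ge\tau/4$, rescaled to unit size. By (3.6) and (3.13), the mean of $\omega(\nabla z)$ over it is bounded in terms of $E$. So $z$ is $\alpha$-Hölder there, and $\log J_z=\log J_\varphi-\log J_\varphi\circ z$ has $\alpha$-Hölder seminorm $O(t^{-2\delta})$. Its supremum is $O(\varepsilon\tau^\kappa t^{-3\delta})$. By interpolation, its $\alpha/2$-Hölder seminorm is bounded.

Choose $\ell$ with $1/\ell\in\mathbb N$ and $\tau/8\le L\ell\le\tau/4$. On the slab $|t-\tau/2|<L\ell$, the map $z$ rescaled by $1/\ell$ is tame, with bounds independent of $\tau$ and with $\|\cdot\|_*\le C\varepsilon$. Apply Step 5 to it upside down.

We obtain a map $g$ that equals $z$ for $t\ge\tau/2$ and the identity for $t\le t_*:=\tau/2-\ell t_\infty$. By (3.7) and (3.13),
$$\begin{gathered}\langle\omega(\nabla g)\rangle\le C\langle\omega(\nabla f)+|f-\mathrm{id}|^2\rangle+C_{E,r}\,\tau,\\ \langle|g-\mathrm{id}|^2+|J_g-1|^2\rangle\le C\langle|f-\mathrm{id}|^2\rangle+C\tau,\end{gathered}\tag{3.14}$$
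again with $C$ independent of $E$.

For a domain $U$, with $d_X=\operatorname{dist}(X,\partial U)$, introduce the norm
$$\|h\|_{\beta,U}=\sup_U|h|+\sup_{X\in U}d_X^{\beta}\,[h]_{C^\beta(B(X,d_X/2))}.$$
The rescaled Hölder seminorms of $J_g$ are bounded independently of $r$. Interpolating with the supremum bounds gives, for some $\beta\in(0,1)$,
$$\|J_g-1\|_{\beta,\{t>t_*\}}\le C_E\,(\varepsilon+r)^\beta .\tag{3.15}$$

***Step 7: The volume-preserving cut-off.*** We first record how to correct a Jacobian. Let $U$ be a smooth bounded domain, let $\int_Uh=0$, and let $\|h\|_{\beta,U}$ be small. Then there is a bi-Lipschitz $\psi:U\to U$, equal to the identity on $\partial U$, with
$$J_\psi=1+h,\qquad|\nabla\psi-I|\le\tfrac12,\qquad\|\nabla\psi-I\|_{L^2}\le C_U\|h\|_{L^2}.\tag{3.16}$$

To see this, arrange the Whitney cubes $Q$ of $U$ in a rooted tree, so that each cube touches its parent and all descendants of $Q$ lie in $CQ$. Let $\chi_Q$ be a standard partition of unity subordinate to slightly enlarged cubes $Q^*$. Let $b_Q$ be a bump of integral one, at the scale of $Q$, supported in the overlap of $Q^*$ with the enlarged parent. Let $m_Q$ be the sum of $\int\chi_{Q'}h$ over $Q$ and its descendants; it vanishes at the root. The functions
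$$h_Q=\chi_Qh-m_Qb_Q+\sum_{Q'\text{ child of }Q}m_{Q'}b_{Q'}$$
have zero mean and sum to $h$. Since $|m_Q|\le\int_{CQ}|h|$, their rescaled $C^\beta$ norms are at most $C\|h\|_{\beta,U}$. The maximal theorem gives $\sum_Q\|h_Q\|_{L^2}^2\le C\|h\|_{L^2}^2$.

Bogovskiĭ's operator on a cube inverts the divergence on functions of zero mean, keeps supports in the cube, and gains one derivative both in $L^2$ and in $C^\beta$ [10]. Apply it to each $h_Q$ and sum. This defines a linear operator $\mathcal R$ with $\operatorname{div}\mathcal Rh=h$ and $\mathcal Rh=0$ on $\partial U$, such that $\nabla\mathcal R$ is bounded in $L^2$ and in $\|\cdot\|_{\beta,U}$.

Write $\det(I+B)=1+\operatorname{tr}B+P(B)$, where $P$ vanishes to second order. The map $k\mapsto h-P(\nabla\mathcal Rk)$ preserves zero mean, because the determinant is a null Lagrangian. It is a contraction on a small ball for $\|\cdot\|_{\beta,U}$. Its fixed point satisfies
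$$\|k\|_{L^2}\le\|h\|_{L^2}+C\|k\|_{\beta,U}\|k\|_{L^2}.$$
Hence $\psi=\mathrm{id}+\mathcal Rk$ satisfies (3.16).

Next, embed $\mathbb T$ in $B_1$ as the boundary of a domain $D_0$ containing the origin. Reparametrizing the normal lines gives a smooth collar $e:\mathbb T\times[-2s_0,2s_0]\to B_1$ with $J_e=1$ and with $t$ increasing outwards. Let $D_s$ be the domain bounded by $e(\mathbb T\times\{s\})$. For small $s_0$ we can fix $\rho_0>0$ with $B_{\rho_0}\subset D_{-s_0}$.

Fix $\kappa$, $E$, and a layer $Z=D_{s+\sigma}\setminus\overline{D}_{s-\sigma}$ with $|s|+\sigma\le s_0$. We claim that there are $\varepsilon>0$ and $C_Z$ with the following property. Suppose that $n\ge5/\sigma$ is an integer, $\tau\in(0,1]$, and $y\in\mathcal A(B_1)$ satisfies
$$\sup_Xn^d\int_{B(X,1/n)\cap B_1}\omega(\nabla y)\le E\tau^\kappa,\qquad n\|y-\mathrm{id}\|_\infty\le\varepsilon\tau^\kappa .\tag{3.17}$$
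Then there are $z^\pm\in\mathcal A(B_1)$ such that

- $z^+=y$ in $D_{s-\sigma}$ and $z^+=\mathrm{id}$ outside $D_s$,
- $z^-=\mathrm{id}$ in $D_s$ and $z^-=y$ outside $D_{s+\sigma}$,

and
$$\int_Z\omega(\nabla z^\pm)\le C_*\int_Z\omega(\nabla y)+C_Z\Big(n^2\int_Z|y-\mathrm{id}|^2+\frac\tau n\Big).\tag{3.18}$$
Here $C_*$ is *independent of $Z$ and $E$*, and no constant depends on $n$ or $\tau$.

To construct $z^-$, take the lift of $e^{-1}\circ y\circ e$ that is close to the identity. Dilate by $n$, and translate vertically so that the level $s$ becomes $t_*$. The result is an $n$-periodic volume-preserving map $f$ to which Step 6 applies, with $E$ and $\varepsilon$ multiplied by a fixed constant. Indeed, conjugation by $e$ or $e^{-1}$ changes the excess density only by a bounded factor and a multiple of the squared displacement.

Transfer $g$ back to $U=D_{s+\sigma}\setminus\overline D_s$. This gives an orientation-preserving local homeomorphism $\tilde g$ of $U$, continuous on $\overline U$, which is the identity on $\partial D_s$ and equals $y$ near $\partial D_{s+\sigma}$. Its degree is $1$ on $y(D_{s+\sigma})\setminus\overline D_s$ and $0$ outside the closure of this set. The degree counts preimages and $\tilde g$ is open, so $\tilde g$ is a homeomorphism onto this set. Since $y$ preserves volume, $\int_U(J_{\tilde g}-1)=0$.

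The bound (3.15) is invariant under dilations. We can therefore choose $r$ and $\varepsilon$, independently of $n$ and $\tau$, so that (3.16) applies to $h=J_{\tilde g}-1$. Put $z^-=\tilde g\circ\psi^{-1}$ on $U$. Then $J_{z^-}=1$, and (3.18) follows from (2.1), (3.14) and (3.16). The same construction upside down gives $z^+$.

***Step 8: Lower semicontinuity and existence.*** Let $y_j\rightharpoonup y$ in $W^{1,p}$ with $\mathcal I(y_j)$ bounded. The convergence is uniform. Weak continuity of minors gives $J_y=1$ and $\mathrm{Cof}\,\nabla y\in L^p$.

For $B(X,R)\Subset\Omega$, let $R_j$ be the distance from $y_j(X)$ to $y_j(\partial B(X,R))$. Then $y_j(B(X,R))\supset B(y_j(X),R_j)$, and Morrey's inequality for $y_j^{-1}$ on the latter ball gives $R\le CR_j^\alpha$. Hence $|y_j(Y)-y_j(X)|\ge cR^{1/\alpha}$ for $Y\notin B(X,R)$. It follows that $y$ is injective, so $y\in\mathcal A(\Omega)$.

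Along a subsequence realizing the lower limit, $W(\nabla y_j)\,dX$ converges weakly* to a measure on $\Omega$. Let $\mu_0$ be the density of its absolutely continuous part. It suffices to show that $\mu_0\ge W(\nabla y)$ a.e.

At almost every $X_0$, the map $y$ is differentiable with $A=\nabla y(X_0)\in\mathrm{SL}(d)$, and the blow-ups of the limit measure converge to $\mu_0(X_0)\,dX$. A diagonal sequence of rescalings of $A^{-1}y_j$ gives $f_j\in\mathcal A(B_2)$ with
$$f_j\to\mathrm{id}\ \text{ uniformly},\qquad W(A\nabla f_j)\,dX\overset{*}{\rightharpoonup}\mu_0(X_0)\,dX .$$
By (3.2), there is $E$ independent of $n$ such that (3.17) holds with $\tau=1$ for each $n$ and all large $j$. Take $s=0$ and insert $z^+$ in (3.1). Using (3.18) and letting $j\to\infty$, we obtain
$$|D_0|\,W(A)\le|D_0|\,\mu_0(X_0)+C|Z|+CC_Z/n,$$
with $C$ independent of $\sigma$ and $n$. Let $n\to\infty$ and then $\sigma\to0$. This proves lower semicontinuity. The direct method, with Poincaré's inequality, completes the proof of (i).

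***Step 9: A Caccioppoli inequality.*** From now on $W$ is strongly quasiconvex and $y$ is a local minimizer. For $A\in\mathrm{SL}(d)$, put
$$W_A(F)=W(AF)-W(A)-P_A{:}(F-I),$$
where the traceless matrix $P_A$ is chosen so that $I$ is a critical point of $W_A$ on $\mathrm{SL}(d)$. For $|A|\le M$ we have $|W_A|\le C\omega$. Constants may now depend on $M$.

Let $f\in\mathcal A(B_1)$ be a translated and rescaled copy of $A^{-1}y$. The affine part of $W_A$ is a null Lagrangian. Hence $f$ minimizes $\int W_A(\nabla f)$ among compactly supported modifications in $\mathcal A(B_1)$ with the same image, and the left side of (3.1) equals $\int W_A(\nabla z)$. We claim that
$$\int_{B_{\rho_0}}\omega(\nabla f)\le\frac{\rho_0^d}{2}\int_{B_1}\omega(\nabla f)+C\int_{B_1}|f-\mathrm{id}|^2,\tag{3.19}$$
provided that $\lambda^2:=\int_{B_1}\big(\omega(\nabla f)+|f-\mathrm{id}|^2\big)$ is small enough. We may assume $\lambda>0$.

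Fix $K$ disjoint layers $Z$ as in Step 7, and one integer $n$ admissible for all of them. Take $E=1$, $\kappa=1/(3p)$ and $\tau=\lambda^3$, so that $\tau^\kappa=\lambda^{1/p}$. Morrey's inequality gives $\|f-\mathrm{id}\|_\infty\le C\lambda^{2/p}$. Thus (3.17) holds for $f$ when $\lambda$ is small.

Strong quasiconvexity tested with $z^+$, and minimality tested with $z^-$, give
$$c_M\int_{D_{s-\sigma}}\omega(\nabla f)\le\int_{D_{s-\sigma}}W_A(\nabla f)+C\int_Z\omega(\nabla z^+),$$
$$\int_{D_{s+\sigma}}W_A(\nabla f)\le C\int_Z\omega(\nabla z^-).$$
Choose the layer on which $\int_Z\omega(\nabla f)$ is smallest. By (3.18),
$$\int_{B_{\rho_0}}\omega(\nabla f)\le\frac CK\int_{B_1}\omega(\nabla f)+C_K\Big(\int_{B_1}|f-\mathrm{id}|^2+\lambda^3\Big),$$
where $C$ does not depend on $K$. Taking first $K$ large and then $\lambda$ small proves (3.19).

***Step 10: Decay of the excess.*** We claim that for each $M$ there is $C_M$ with the following property. For every $\theta\in(0,\frac12)$ there is $\lambda_0>0$ such that, if $B(X,R)\subset\Omega$, $|A|\le M$ and
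$$\lambda^2:=\big(\omega(A^{-1}\nabla y)\big)_{B(X,R)}\le\lambda_0^2,$$
then some $A'\in\mathrm{SL}(d)$ satisfies
$$|A'-A|\le C_M\lambda,\qquad\big(\omega(A'^{-1}\nabla y)\big)_{B(X,\theta R)}\le C_M\theta^2\lambda^2 .\tag{3.20}$$

Suppose this fails along a sequence of balls, with $A_j\to A$ and $0<\lambda_j\to0$. Let $f_j\in\mathcal A(B_1)$ be the rescaled copies of $A_j^{-1}y$, normalized so that $f_j-\mathrm{id}$ has zero mean. Then $f_j\to\mathrm{id}$ uniformly. Along a subsequence, $u_j=(f_j-\mathrm{id})/\lambda_j$ converges to some $u$, weakly in $H^1$ and strongly in $L^2$. Expanding the determinant shows that $|\operatorname{tr}(F-I)|\le C\omega(F)$ on $\mathrm{SL}(d)$. Hence $\operatorname{div}u=0$.

Let $T_A$ be the stress belonging to $W_A$. It is $C^1$ in $(A,F)$ and vanishes at $F=I$. The stress control in (3.2) gives $|T_A|\le C(1+\omega)$. Consequently, for every $\eta>0$,
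$$|T_A(F)-\mathbb L_A(F-I)|\le\eta|F-I|+C_\eta\,\omega(F).\tag{3.21}$$
Here $\mathbb L_A$ is the derivative of $T_A$ at $I$, composed with the projection onto traceless matrices.

Let $v\in C_c^\infty(B_1;\mathbb R^d)$ be solenoidal, with flow $\Phi_s$. For large $j$ we have $\operatorname{supp}v\subset f_j(B_1)$, so $\Phi_s\circ f_j$ is a competitor. The stress control justifies differentiation under the integral, which gives
$$\int_{B_1}T_{A_j}(\nabla f_j){:}(\nabla v)(f_j)\,dX=0 .$$
Divide by $\lambda_j$ and use (3.21). In the limit,
$$\int_{B_1}\mathbb L_A\nabla u{:}\nabla v\,dX=0 .$$

Expanding (3.1) for $z=\Phi_s$ to second order in $s$ gives $\int\mathbb L_A\nabla v{:}\nabla v\ge2c_M\int|\nabla v|^2$. Thus $\mathbb L_A$ is uniformly positive on the matrices $a\otimes b$ with $a\cdot b=0$. Together with a pressure $\pi\in L^2$, the field $u$ therefore solves the constant-coefficient system
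$$-\operatorname{div}\mathbb L_A\nabla u+\nabla\pi=0,\qquad\operatorname{div}u=0,$$
which is elliptic in the sense of Douglis and Nirenberg. The interior estimates for such systems [13] give $|\nabla u|+|\nabla^2u|\le C$ on $B_{1/2}$.

The matrix $B=\nabla u(0)$ is traceless. Put $A_j'=A_je^{\lambda_jB}$ and $f_j'=e^{-\lambda_jB}f_j$. Then $(f_j'-\mathrm{id})/\lambda_j\to u-BX$ in $L^2$. By (2.1), a subsequence of $\lambda_j^{-2}\omega(\nabla f_j')\,dX$ converges weakly* to a finite measure $\mu$ on $B_1$.

On any fixed ball $B(Y,\varrho)\Subset B_1$, apply (3.19) to $f_j'$ after rescaling and subtracting the mean displacement. Its smallness condition holds for large $j$. Passing to the limit and using Poincaré's inequality, we get
$$\mu\big(B(Y,\rho_0\varrho)\big)\le\frac{\rho_0^d}{2}\,\mu\big(\overline B(Y,\varrho)\big)+C\int_{B(Y,\varrho)}|\nabla u-B|^2 .$$
Multiply by $\varrho^{-d}$, integrate in $Y$ against a nonnegative test function, and let $\varrho\to0$. The result is the inequality of measures
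$$\rho_0^d\,\mu\le\tfrac12\rho_0^d\,\mu+C|\nabla u-B|^2\,dX .$$
Hence $\mu(\overline B_\theta)\le C\theta^{d+2}$, with $C$ independent of $\theta$ and of the sequence. If $C_M$ is large enough, (3.20) holds with $A_j'$ for large $j$. This contradiction proves the claim.

Finally, let $X_0\in\Omega_0$ with associated matrix $A$, and let $\beta<1$. Take $M=|A|+1$, and choose $\theta$ with $C_M\theta^2\le\theta^{2\beta}$. Choose $R$ so that the excess on $B(X_0,R)$ is sufficiently small. It is then small on $B(X,R)$ for all $X$ near $X_0$.

Iterate (3.20) at each such $X$. The increments of the matrices form a small geometric series, so the matrices remain bounded by $M$. The mean-square oscillation of $\nabla y$ on $B(X,\theta^kR)$ is therefore $O(\theta^{2\beta k})$. By Campanato's criterion, $\nabla y$ is $\beta$-Hölder near $X_0$. In particular $\Omega_0$ is open. It contains almost every common $L^p$-Lebesgue point of $\nabla y$ and $\mathrm{Cof}\,\nabla y$, so it has full measure. This proves (ii). ∎

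**Remark 3.3 (*Injectivity*).** For pure displacement problems, the injectivity in Definition 3.1 is usually no restriction. If the boundary values are those of a homeomorphism of $\overline\Omega$ onto the closure of a Lipschitz domain, every deformation of finite energy is injective in $\Omega$ by [3, Thm. 2].

## 4 Examples and remarks

**Example 4.1 (*Incompressible Ogden materials*).** Let $d=3$ and $U=(F^\top F)^{1/2}$. Consider
$$W(F)=\sum_ia_i\operatorname{tr}U^{\alpha_i}+\sum_jb_j\operatorname{tr}U^{-\beta_j},\qquad a_i,b_j>0,\quad\alpha_i,\beta_j\ge1,$$
with $\max_i\alpha_i=\max_j\beta_j=p>3$. The principal stresses are sums of the same powers of the principal stretches, so (3.2) holds.

Each term is convex in $F$ or in $F^{-1}$. The two leading terms are strictly convex, have $p$-growth, and have positive definite Hessians at invertible matrices. At an increment $H$ they therefore exceed their tangent planes by at least $c_M(|H|^2+|H|^p)$. In (3.1), both $\nabla z-I$ and $(\nabla z)^{-1}-I$ have integral zero. Hence $W$ is strongly quasiconvex, and all its minimizers in $\mathcal A(\Omega)$ are partially regular.

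For $d=2$ we have $\operatorname{tr}U^{-q}=\operatorname{tr}U^q$. It is then enough that the largest exponent exceeds $2$.

**Example 4.2 (*Quasiconvexity on the constraint only*).** Let $0\le W_0\in C^2(\mathrm{SL}(d))$ be quasiconvex and have an energy-controlled stress. No extension of $W_0$ beyond $\mathrm{SL}(d)$ is required. Integrating the stress control along the polar decomposition gives $W_0(F)\le C(|F|+|F^{-1}|)^q$ for some $q$. If $p\ge q$ and $p>d$, both parts of Theorem 3.2 apply to
$$W_0(F)+\epsilon\big(|F|^p+|\mathrm{Cof}\,F|^p\big)\qquad\text{for every }\epsilon>0 .$$

**Remark 4.3 (*Neo-Hookean and Mooney–Rivlin materials*).** The lower bound on $W$ in (3.2) is used only in Step 8. If a local minimizer is locally Lipschitz, then $\omega(\nabla f)$ is comparable to $|\nabla f-I|^2$ in Step 9. For such a minimizer it suffices to have (3.1) with $|\nabla z-I|^2$ in place of $\omega(\nabla z)$. Thus (ii) also holds for locally Lipschitz local minimizers of $a|F|^2+b|\mathrm{Cof}\,F|^2$ with $a>0$, $b\ge0$. This is true in every dimension and needs no nondegeneracy condition of the kind used in [16].

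**Remark 4.4 (*Limitations*).** Step 4 composes a deformation with an inverse deformation, which is why $F$ and $\mathrm{Cof}\,F$ must have the same growth exponent. The condition $p>d$ supplies the Hölder continuity used in Steps 3 and 7. Unequal exponents for $d\ge3$, and $p\le d$ without a Lipschitz assumption, are not covered. Quasiconvexity is tested with Sobolev homeomorphisms, as lower semicontinuity requires [5]; we do not show that smooth test maps suffice. Nor do we claim that the singular set is empty.
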